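# Whitehead's problem is solvable in polynomial time in every fixed rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the shortest cyclic words in an $\mathrm{Aut}(F_r)$-orbit have length $n$, then there are $O_r(n^{2r-3})$ of them. The exponent is sharp. This answers a question of Myasnikov and Shpilrain and shows that Whitehead's algorithm runs in polynomial time in every fixed rank. We also prove that primitivity, length minimization and automorphic equivalence can be solved in deterministic polynomial time when words are given by straight-line programs. This settles two problems of Kapovich.

## 1. Introduction

Whitehead's problem asks whether two elements of the free group $F_r$ lie in the same $\mathrm{Aut}(F_r)$-orbit. Whitehead's algorithm [W] first shortens both cyclic words by elementary automorphisms, in quadratic time. It then searches the set of shortest cyclic words in the orbit, which Whitehead proved is connected under elementary automorphisms. The running time is governed by the size of this set.

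**Previous results.** Myasnikov and Shpilrain [MS] asked whether this size is polynomial in the length $n$, and proved that it is for $r=2$. Khan [Kh] found the exact bound in rank two. Lee [L1, L2] proved the bound $O(n^{2r-3})$ under the hypothesis that the generators occurring in the word occur pairwise different numbers of times, and showed that this exponent is attained. The unconditional bound is stated as a conjecture in [L2]. The generic-case complexity is linear [KSS], but for $r\ge3$ the known worst-case bounds were exponential; see the 2026 survey [Sh].

A *compressed word* is a word given by a straight-line program (SLP). Its length can be exponential in the size of the program. Kapovich [Ka] proved that compressed primitivity is in NP for fixed $r$ and in P for $r=2$, and that minimality can be tested in polynomial time. He asked whether compressed primitivity is in P, or at least in coNP, for $r\ge3$. He also asked for the complexity of compressed minimization, which was open even for $r=2$.

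**Theorem A.** For each $r\ge2$ there is a constant $C_r$ with the following property. If the shortest cyclic words in an $\mathrm{Aut}(F_r)$-orbit have length $n\ge1$, then there are at most $C_rn^{2r-3}$ of them. The same holds for orbits of finite tuples of cyclic words, with $n$ the least total length. Consequently, Whitehead's algorithm runs in time $O_r(n^{2r-2})$ on words of length at most $n$.

**Theorem B.** Fix $r\geq2$. There are deterministic polynomial-time algorithms which, given SLPs for $u,v\in F_r$,

1. find an automorphism $\varphi$ minimizing the cyclic length of $\varphi(u)$, and in particular decide whether $u$ is primitive;
2. decide whether some automorphism takes $u$ to $v$, and find one if so.

Automorphisms are output as SLPs for the images of the generators. The degrees of the polynomials depend on $r$; we make no claim when $r$ is part of the input.

**Method.** A word assigns a weight to each free splitting of $F_r$. Every length-minimizing basis is adapted to a splitting of least weight (§3). Modulo the stabilizer of the word there are boundedly many such splittings, because they are arcs on a surface of bounded complexity (§4). Given bases of the vertex groups, each end of the splitting edge can slide only along a line (§5). Induction on the rank then gives Theorem A. Theorem B also uses a descent that halves the excess weight at each step, and a recompression argument that keeps the programs small.

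Several ideas come from earlier work. Cuts were applied to Whitehead minimization in [RVW] and to line patterns in [CM]. Uncrossing, contraction and tracks come from [GH, DD]. Section 4 is an equivariant relative of the cactus theorem for minimum cuts (see [EP]), and Lemma 5.1(c) is analogous to a result of [DV]. The recompression follows ideas of [PR, KP].

## 2. Networks and cuts

Throughout, $F$ is free of finite rank $r\ge1$, with boundary $\partial F$.

### Trees and networks

A *tree* is a simplicial tree with at least one edge and no leaves, on which $F$ acts cocompactly with trivial edge stabilizers. It is *free* if the vertex stabilizers $G_v$ are also trivial. A *splitting* is a tree with one orbit of edges.

A *half-tree* is a component of the complement of an open edge. The *branches* at $v$ are the half-trees cut off by edges at $v$ and not containing $v$. A *blow-up* of a tree replaces each vertex with $G_v\ne1$, equivariantly, by a Cayley tree of $G_v$, with a choice of attaching vertex for each branch.

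A *network* is a nonempty graph $N$ with a free cocompact $F$-action and invariant positive integer edge capacities. We may ignore loops of $N$ and merge parallel edges, adding their capacities. Write $\Omega$ for the vertex set and $\Delta=F\backslash N$. Let $K_u$ be the stabilizer of the component containing $u\in\Omega$.

A *placement* in a tree is an equivariant map $p$ from $\Omega$ to its vertices. It sends each edge of $N$ to a geodesic. Its *length* $\ell(p)$ is the sum, over the edges of $\Delta$, of capacity times geodesic length.

For an ordered basis $B$, let $\ell(B)$ be the least length of a placement in the Cayley tree $T_B$. Put $\mu(N)=\min_B\ell(B)$, and call $B$ *minimal* if it attains this value.

Label the edges of $T_B$ by $x_1,\dots,x_r$. A placement then labels the oriented edges of $\Delta$ by reduced words. Moving one orbit of vertices multiplies the incident labels by a common word; we call this a *gauge change*. The *type* of $B$ is the labelling up to gauge changes.

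The bases $B$ and $\psi(B)$ have the same type exactly when $\psi$ lies in
$$\mathcal G(N)=\{\psi\in\mathrm{Aut}(F):\psi\text{ agrees with an inner automorphism on each }K_u\}.$$
Every such $\psi$ is induced by a $\psi$-equivariant automorphism of $N$ covering the identity of $\Delta$.

**Example.** Given $w_1,\dots,w_k$, take $k$ copies of $F$, and join $g$ to $gw_i$ in the $i$th copy with capacity 1. Then $\ell(B)$ is the total cyclic length of the $w_i$ in the basis $B$. The types of minimal bases are exactly the shortest tuples of cyclic words in the orbit.

### Cuts

A placement in a free tree compactifies $\Omega$ by $\partial F$, independently of choices. A *cut* is a set $X\subseteq\Omega$ such that $X$ and $X^c$ have no common limit point. Its limit set $\partial X$, called its set of *ends*, is clopen. By compactness there is a finite subtree such that the preimage of each half-tree disjoint from it lies in $X$ or in $X^c$.

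Write $c(X,Y)$ for the total capacity between disjoint sets. Write $\delta X$ for the set of edges leaving $X$, and put $d(X)=c(X,X^c)$, which is finite for a cut. Checking edge by edge gives
$$d(X\cap Y)+d(X\cup Y)\le d(X)+d(Y),\qquad d(X\setminus Y)+d(Y\setminus X)\le d(X)+d(Y),\tag{1}$$
$$d(Z\cap Y)+d(Z\setminus Y)=d(Z)+2c(Z\cap Y,Z\setminus Y).\tag{2}$$

The *weight* of a clopen set $A$ is $\omega(A)=\min\{d(X):\partial X=A\}$. We use the following terms.

- A cut $X$ is *tight* if $d(X)=\omega(\partial X)$.
- It is *essential* if $X$ and $X^c$ are infinite.
- A *mincut* is an essential cut of least capacity. This capacity is denoted $m=m(N)$.
- Two cuts *cross* if all four sets in their common refinement are infinite.

**Lemma 2.1 (absorption).** We have $d(Y\cup Z)\le d(Y)$ if either

(a) $Z$ is tight and $\partial Z\subseteq\partial Y$, or

(b) $Z$ is a mincut and $Y\cap Z$ is infinite.

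*Proof.* In both cases $d(Y\cap Z)\ge d(Z)$. Apply (1). ∎

Applying this to $Y^c$ lets us absorb $Z$ into the complement instead.

Given a placement $p$, we identify a half-tree $Z$ with the essential cut $p^{-1}(Z)$. Double counting gives $\ell(p)=\sum d(Z)$, with one term for each orbit of edges of the tree. Call $p$ *tight* if all half-trees are tight.

**Lemma 2.2.** A placement in a tree has least length if and only if it is tight.

*Proof.* Tight placements clearly have least length. Suppose that $p$ is not tight. By (1), after passing to a complement if necessary, there is an *improving pair* $(Z,A)$: a half-tree $Z$ and a finite set $A\subseteq Z^c$ with $d(Z\cup A)<d(Z)$. Say that $Z$ is a branch at $v$. Choose the pair to minimize first $|A|$ and then the distance from $v$ to $p(A)$.

Suppose that $A$ meets another branch $Z'$ at $v$. The second inequality of (1), applied to $Z\cup A$ and $Z'$, shows that $(Z,A\setminus Z')$ or $(Z'^c,A\cap Z')$ is improving. Either contradicts our choice, so $p(A)=\{v\}$.

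For $1\ne g\in G_v$, the same inequality applied to $Z\cup A$ and $g(Z\cup A)$ shows that $(Z,A\setminus gA)$ or $(Z,A\setminus g^{-1}A)$ is improving. Hence $A\cap gA=\emptyset$. We may therefore move $A$ equivariantly across the edge into $Z$, which reduces $\ell(p)$. ∎

Write $\omega(S)$ for the weight of the ends of a half-tree of a splitting $S$. Define $\omega(b)$ similarly for $b\in B$, using a $b$-edge of $T_B$. Then $\ell(B)=\sum_{b\in B}\omega(b)$.

A *support* of an essential cut $Y$ in a tree is a minimal nonempty finite subtree $P$ such that every half-tree disjoint from $P$ has all its ends in $\partial Y$ or all in $\partial Y^c$. If $P$ has edges, then by minimality each half-tree cutting off a single leaf of $P$ has ends of both kinds. Thus the edges of $P$ are exactly those whose half-trees cross $Y$.

### Local networks

Fix a tight placement in a tree $S$, and a vertex $v$. Contract each branch at $v$ to a single vertex, called an *atom*, and delete loops. The result $N_v$ is a network for $G_v$, or a finite graph if $G_v=1$.

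The cuts of $N_v$ are the cuts of $N$ that divide no atom. We call these cuts *local*. They have the same capacity in both networks, and their ends in $N_v$ are obtained by intersecting with $\partial G_v$. Any cut of $N$ divides only finitely many atoms. Absorbing these atoms proves the next lemma.

**Lemma 2.3.** (a) A cut with support $\{v\}$ can be replaced by a local cut with the same ends and no greater capacity.

(b) If $G_v\ne1$ and all branches at $v$ are mincuts, then the weight function of $N_v$ is
$$\omega_v(A)=\min\{\omega(A'):A'\cap\partial G_v=A\}.$$

A basis $B$ is *adapted* to a splitting $S$ if $S$ is the Bass–Serre tree of the HNN extension of $\langle B\setminus\{b\}\rangle$ with stable letter $b$, or of $\langle B_1\rangle*\langle B_2\rangle$ for a partition of $B$. Put $\epsilon=1$ in the first case and $\epsilon=0$ in the second. Let $\mu(S)$ be the least length of an adapted basis.

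Suppose that $r\ge2$. Then the vertex groups of $S$ are nontrivial and have smaller rank. Up to conjugation and signed permutation, the adapted bases are those read from blow-ups of $S$. A blow-up is specified by bases $B_v$ of the one or two vertex groups, and an equivariant *attaching map* $q$ from atoms to vertices of the trees $T_{B_v}$. There are two orbits of atoms in total.

**Lemma 2.4.** Fix any tight placement $p$ in $S$. Let $\ell(B_v,q)$ be the least length of a placement of $N_v$ in $T_{B_v}$ extending $q$. Then
$$\ell(B)=\epsilon\,\omega(S)+\sum_v\ell(B_v,q),\qquad\mu(S)=\epsilon\,\omega(S)+\sum_v\mu(N_v).$$

*Proof.* Local placements extending $q$ correspond to lifts of $p$ to the blow-up. It therefore suffices to find a tight lift. Take a tight placement $p'$ in the blow-up, and project each $p'(u)$ to the Cayley tree lying over $p(u)$. For an edge over $v$, this changes the corresponding cut only by finitely many absorptions of atoms as in Lemma 2.1(a). So that cut remains tight. The other edges give the half-trees of $p$. ∎

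The label of an edge of $\Delta$ under such a lift is a concatenation of local labels and stable letters, in a pattern determined by $(S,p)$. This gives the following.

**Observation 2.5.** For fixed $(S,p)$, the type of $B$ is determined, up to signed permutation, by the labellings of the local networks modulo gauge changes at vertices other than atoms.

## 3. Lightest splittings

Call a splitting *lightest* if its weight is $m$.

For a clopen set $A$, choose a cut $X\subseteq F$ in a Cayley graph with $\partial X=A$, and put
$$\chi_A(g)=\sum_{h\in F}\big(1_X(hg)-1_X(h)\big).$$
This finite sum is independent of $X$. It is a homomorphism in $g$ and is additive in $A$. For a $b$-edge of $T_B$ it is, up to sign, the exponent sum $\chi_b$ of $b$. Let $V_t\le\mathrm{Hom}(F,\mathbb Q)$ be spanned by the $\chi_A$ with $\omega(A)\le t$.

**Theorem 3.1.** Every network has the following properties.

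(a) A lightest splitting exists.

(b) Every lightest splitting $S$ has $\mu(S)=\mu(N)$.

(c) If $B$ is minimal, then $\{\chi_b:\omega(b)\le t\}$ is a basis of $V_t$ for every $t\geq0$.

(d) Every minimal basis is adapted to a lightest splitting.

In rank one this is immediate, since there are only two ends. Let $r\ge2$, and assume the theorem in smaller ranks.

**Lemma 3.2 (descent).** Let $S$ be a splitting with a tight placement, and put $k=\omega(S)$. Let $k'\le k$ be the least capacity of an essential cut of $N$ that is local at some vertex. Then
$$k'-m\le\tfrac12(k-m).$$
Moreover, there is a splitting $S'$ with $\omega(S')\le k'$ and an adapted basis of length at most $\mu(S)+2k$.

*Proof.* Let $Y$ be a mincut. If its support is a vertex, then $k'=m$ by Lemma 2.3(a). Otherwise two leaves of the support give disjoint half-trees $Z_1,Z_2$. Each of the four cuts $Z_i\cap Y$ and $Z_i\setminus Y$ is essential and supported at a vertex. Summing (2) over $i$ gives $4k'\le2k+2m$, which is the stated inequality.

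To construct $S'$, replace each vertex $v$ by the Cayley tree of a minimal basis of $N_v$, with a tight placement. We then distinguish an orbit of edges of capacity $k'$.

*Case 1: $k'=m(N_v)$ for some $v$.* By induction, choose the minimal basis at $v$ to be adapted to a lightest splitting of $N_v$. Use the corresponding blow-up in place of the Cayley tree, and distinguish its splitting edges.

*Case 2: otherwise.* Then $k'$ is attained by a finite set $A$ of vertices of some $N_v$ that contains an atom $\alpha$. Choose $A$ minimal under inclusion, so that it is connected. For $1\ne g\in G_v$, both $A\setminus gA$ and $gA\setminus A$ contain atoms, because no nonempty finite set of atoms is $g$-invariant. By (1), both have capacity $k'$. Hence $A\cap gA=\emptyset$.

Move every $gA$ to the position of $g\alpha$. If a half-tree $Z$ contains $g\alpha$, then $d(Z\cap gA)\ge k'$, so $d(Z\cup gA)\le d(Z)$. Each half-tree changes by finitely many such absorptions, so the placement stays tight. Now attach a new edge at the position of each $gA$, and move $gA$ to its far end. Distinguish these new edges.

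In either case, reattach the edges of $S$ at the positions of their atoms. This gives a free tree with a placement of length at most $\sum_v\mu(N_v)+k+k'$. Let $S'$ be its collapse onto the distinguished edges. In the quotient graph, collapse a maximal forest in the complement of the distinguished edge. This gives the required basis. ∎

*Proof of Theorem 3.1.* Iterating the lemma proves (a), in at most $\log_2(k+1)+1$ steps.

Put $\nu(N)=\sum_{t\ge0}(r-\dim V_t)$. Every basis satisfies
$$\ell(B)=\sum_{t\ge0}\#\{b:\omega(b)>t\}\ge\nu(N).\tag{3}$$
Equality holds exactly when $B$ has the property in (c).

Let $S$ be lightest. Splitting the sum defining $\chi_A$ into cosets expresses its restriction to $G_v$ as a finite sum of homomorphisms $\chi_{f^{-1}A\cap\partial G_v}$. By Lemma 2.3(b), restriction maps $V_t$ into $V_t(N_v)$. The kernel of restriction to the vertex groups has dimension $\epsilon$, and $V_t=0$ for $t<m$. Summing over $t$ and using induction gives
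$$\nu(N)\ge\epsilon m+\sum_v\nu(N_v)=\epsilon m+\sum_v\mu(N_v)=\mu(S).$$
Together with (3), this proves (b) and (c).

For (d), we are done if some $b\in B$ has weight $m$. Otherwise $V_m=0$ by (c). Fix a tight placement in $T_B$, and choose a mincut $Y$ crossing as few half-trees as possible.

Suppose that $Y$ crosses $Z$, and put $t=d(Z)$. By (c), $\chi_{\partial Z}\notin V_{t-1}$. So, after complementing $Y$ if necessary, $d(Z\cap Y)\ge t$. By (1), $Y\cup Z$ is a mincut. A support of it is contained in the support of $Y$ with the part in $Z$ removed. This contradicts the choice of $Y$.

Thus $\partial Y$ is the set of ends of a union of branches at one vertex. Since $\chi_{\partial Y}=0$, the letters labelling these branches form a set $B_1^{\pm1}$. Hence $\langle B_1\rangle*\langle B\setminus B_1\rangle$ has weight $m$. ∎

## 4. There are boundedly many lightest splittings

**Theorem 4.1.** For $r\ge2$, the number of $\mathcal G(N)$-orbits of lightest splittings is bounded in terms of $r$ alone.

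### The case $m=0$

A splitting has weight zero exactly when every $K_u$ fixes a vertex. Apply Theorem 3.1(d) and Lemma 2.4 repeatedly to a minimal basis $B$. This partitions $B$ to give a decomposition $F=H_1*\cdots*H_k*F'$ with two properties. Every nontrivial $K_u$ is conjugate into some $H_i$, and no $H_i$ has a splitting in which all the $K_u$ it contains fix vertices.

Each $H_i$ therefore fixes a vertex of every lightest splitting. By Kurosh's theorem, the vertex groups of such a splitting are free products of free groups and conjugates of the $H_i$, with each $i$ occurring once. Two splittings with the same distribution of the $H_i$ and the same ranks differ by an automorphism acting on each $H_i$ by conjugation. So every orbit contains a splitting to which $B$ is adapted.

### The case $m>0$

Delete the finite components of $N$. This changes neither $\omega$ nor $\mathcal G(N)$. In this section "mincut" always means a mincut of $N$.

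**Step 1: a maximal tree.** Start with a lightest splitting and a tight placement. Perform the following equivariant refinements while possible.

- **(R1)** If $G_v\ne1$ and $m(N_v)=m$, replace $v$ by a lightest splitting of $N_v$, using a tight placement of $N_v$.
- **(R2)** Suppose that a finite set $A$ of vertices of $N_v$ is a mincut disjoint from its other $G_v$-translates, and that $A$ and its complement in $N_v$ each have at least two elements. Move $A$ to the far end of a new edge at $v$.

All half-trees remain mincuts, and every vertex of valence two is occupied by a vertex of $N$. Call the vertices of valence at least three *nodes*, and the segments between consecutive nodes *long edges*. There are at most $3r-3$ orbits of long edges. So the process stops after at most $3r+|V\Delta|$ moves. Let $S$ be the resulting tree.

A *ring* at $v$ is a component of $N_v$ that consists of atoms, has all edges of capacity $m/2$ after merging, and is either

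- a triangle equal to all of $N_v$, or
- a line $\dots,h^{-1}\alpha,\alpha,h\alpha,\dots$ with $h\in G_v$.

A *link* is the set of edges of $N$ joining two adjacent atoms of a ring.

**Claim 1.** If $G_v\ne1$, every finite set $A$ of at least two vertices of $N_v$ that is a mincut is an interval in a ring.

The set $A$ is connected. Indeed, a component of $A$ containing an atom has capacity at least $m$, and every other component has positive capacity.

Choose a minimal mincut $A_0\subseteq A$ with at least two elements. Since (R2) does not apply, $A_0$ meets $hA_0$ for some $1\ne h\in G_v$. As in Lemma 3.2, $A_0\setminus hA_0$ is a mincut, so it is a single atom $\alpha$. It follows that $A_0=\{\alpha,h\alpha,\dots,h^j\alpha\}$. By (1), $A_0\cap hA_0$ is a mincut, so $j=1$.

Now $d(A_0)=m$ gives $c(\alpha,h\alpha)=m/2$. All the capacity at $\alpha$ therefore goes to $h^{\pm1}\alpha$, and the atoms $h^i\alpha$ form a ring. Since $A$ is connected, the claim follows.

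**Step 2: mincuts run through rings.** Let $Y$ be a mincut whose set of ends is not that of a half-tree of $S$. By (2), every half-tree $Z$ crossed by $Y$ satisfies
$$c(Z\cap Y,Z\setminus Y)\ge m/2.\tag{4}$$
So the support $P$ of $Y$ has at most two leaves. It is a path between nodes, possibly a single node.

Say that $Y$ *separates* a link if one of its two atoms has its ends in $\partial Y$ and the other has its ends in $\partial Y^c$.

**Claim 2.** Let $v$ be a node of $P$, and let $C$ be the set of atoms at $v$ crossed by $Y$. Then $C$ lies in a ring at $v$ with the following properties.

(i) $Y$ separates $2-|C|$ links of this ring.

(ii) For each $\alpha\in C$, absorbing atoms other than $\alpha$ turns $Y$ into a mincut that contains one neighbour of $\alpha$ and is disjoint from the other.

First absorb all uncrossed atoms at $v$, which does not change $\partial Y$.

Suppose that $G_v\ne1$. By Lemma 2.3(b) and the failure of (R1), we may complement $Y$ so that $\partial Y$ misses $\partial G_v$. Absorbing $C$ into $Y$ gives a mincut $A$ that is finite in $N_v$. It has at least two elements, since otherwise $Y$ would be an atom or would lie in an atom that it crosses. By Claim 1, $A$ is an interval in a ring.

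For $\alpha\in C$, absorbing $\alpha$ into the complement instead shows that $A\setminus\{\alpha\}$ is also a mincut. So $\alpha$ is an endpoint of $A$. Both assertions follow.

Suppose that $G_v=1$. The failure of (R2) gives $C\ne\emptyset$. Take $\alpha\in C$. If $C$ contains a second atom, absorb it on the side opposite to some third atom. Then $Y\setminus\alpha$ and $Y^c\setminus\alpha$ are local mincuts, and the failure of (R2) makes each a single atom. So $N_v$ consists of three atoms, each of degree $m$, and is a ring. Again both assertions follow.

**Step 3: the surface.** Let $E$ be a long edge, and let $\alpha,\alpha'$ be the atoms at its endpoints that point along $E$. Call $E$ a *band* if both atoms lie in rings and some mincut $Y_E$ contains one neighbour of each and is disjoint from the other neighbour of each. Choose the $Y_E$ equivariantly.

Every long edge of the path $P$ is a band. Indeed, the absorptions in Claim 2(ii) at its two endpoints take place in the disjoint sets $\alpha^c$ and $\alpha'^c$.

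By (4), every edge of $\delta Y_E$ lies inside $\alpha^c$ or inside $\alpha'^c$. So membership in $Y_E$ consistently two-colours the vertices and edges of $N$ whose images meet the interior of $E$. The two links at $\alpha$ have different colours, and so do the two links at $\alpha'$.

Take a blow-up $T$ of $S$ and thicken it equivariantly as follows.

- Replace each vertex carrying a triangular ring by a hexagon. Its boundary alternates between *ports*, one for each atom, and *sides*, one for each link.
- For each linear ring, glue one boundary line of a strip to the periodic path through the attaching points of its atoms. Divide the other boundary line into alternating ports and sides.
- Replace each band by a rectangle joining its two ports, so that each long side of the rectangle joins two sides of the same colour.
- Attach every other edge at a ring atom to the midpoint of its port.

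The resulting space $\mathcal X$ is simply connected, and $F$ acts freely and cocompactly on it. The hexagons, strips and rectangles form a surface $\widetilde\Sigma$, attached to the rest of $\mathcal X$ only along its boundary. Its quotient $\Sigma$ is compact, possibly disconnected or nonorientable, and has $O(r)$ pieces.

The network maps equivariantly to $\mathcal X$ *avoiding the interior of the surface*. An edge passes through a ring along the side of its link. In a band, vertices and edges lie on the long side of their colour. Consequently, every homeomorphism of $\Sigma$ fixing the boundary pointwise extends by the identity to $F\backslash\mathcal X$ and induces an element of $\mathcal G(N)$.

**Step 4: mincuts are arcs.** By Claim 2(i), $Y$ separates two disjoint links. Their sides lie in one component of $\widetilde\Sigma$, since $P$ consists of bands joined through rings. After absorption, $\delta Y$ contains both links. As they have total capacity $m$, it equals their union.

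Join the midpoints of the two sides by an embedded arc $\gamma$ in $\widetilde\Sigma$. This arc separates $\mathcal X$. The vertices of $N$ on one side form a cut $Y'$ with $\delta Y'=\delta Y$. Thus $d(Y\triangle Y')=0$. Since $m>0$, the arc induces the partition $\{\partial Y,\partial Y^c\}$ of the ends.

Now let $Y$ be a half-tree of a lightest splitting, so that it crosses none of its translates. We show that $\gamma$ can be chosen to project to a simple arc.

The sides and the long sides of rectangles join into maximal intervals or lines in $\partial\widetilde\Sigma$, which we call *shores*. Sliding an endpoint along a shore does not change the partition of ends. The endpoints of $\gamma$ lie on different shores, because $Y$ is essential.

Shrink the rectangles so that their ports are glued directly. Make each hexagon a regular right-angled hyperbolic hexagon, and each strip a row of such hexagons, one per port. Each component of $\widetilde\Sigma$ becomes a convex right-angled region of the hyperbolic plane. The shores are geodesic and are uniformly separated.

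Take $\gamma$ to be the common perpendicular of its two shores. It is not an unglued port, since these induce the partitions of half-trees of $S$. Distinct perpendiculars to one shore are disjoint. So if two distinct translates of $\gamma$ meet, they cross transversally and end on four different shores. Each of the four resulting quadrants is then noncompact or contains an unglued port, where an infinite half-tree is attached. Thus $Y$ would cross one of its translates, a contradiction.

Apart from the at most $3r-3$ splittings given by long edges of $S$, every lightest splitting is therefore dual to a simple arc in $\Sigma$. We may slide its endpoints into a fixed finite set. By the classification of surfaces, there are finitely many such arcs up to homeomorphisms fixing the boundary. There are finitely many possibilities for $\Sigma$ in each rank, so Theorem 4.1 follows. ∎

We need the following consequence of the construction in §7.

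**Addendum 4.2.** Let $m>0$ and $\Gamma=F\backslash T$. Every orbit of lightest splittings has a representative with an adapted basis of the following form. Each basis element is a product of boundedly many edges of $\Gamma$ and paths joining attaching points of adjacent ring atoms. The bound depends only on $r$ and $|V\Delta|$.

*Proof.* This is clear for edges of $S$. For each possible $\Sigma$, fix a finite list of representative arcs. After cutting along one of them, every component of the surface has some unattached boundary. It therefore collapses to a graph containing its attaching circles and points. Fix these collapses once and for all.

Adding an edge dual to the arc gives a graph homotopy equivalent to $F\backslash\mathcal X$. It consists of edges of $\Gamma$ and boundedly many fixed paths in $\Sigma$. Each fixed path maps to a product of the stated form in $\Gamma$. Collapsing a maximal forest in the complement of the dual edge gives the basis. ∎

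## 5. Attaching points and the proof of Theorem A

Fix a free tree in which tight placements have length $n$. Let $I(u)$ be the set of positions of $u\in\Omega$ in tight placements. Different components of $\Delta$ can be placed independently.

**Lemma 5.1.**

(a) If $K_u=1$, tight placements are constant on the component of $u$, and $I(u)$ contains every vertex.

(b) If $K_u$ is infinite cyclic, $I(u)$ is the vertex set of its axis.

(c) If $K_u$ is nonabelian, $I(u)$ lies in a segment of length at most $6n$.

(d) Every placement $p_0$ is within uniform distance $6\ell(p_0)$ of a tight placement.

*Proof.* Part (a) is clear. In (b), projecting the component to the axis strictly reduces length unless the component already lies there. Translating it along the axis preserves length.

For (c), suppose that tight placements $p_1,p_2,p_3$ put $u$ in pairwise disjoint half-trees $Z_1,Z_2,Z_3$. Put $X_i=p_i^{-1}(Z_i)$ and $X_i'=X_i\setminus\bigcup_{j\ne i}X_j$. Checking edge by edge gives
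$$d(X_1\cap X_2\cap X_3)+\sum_id(X_i')\le\sum_id(X_i).$$
Since $X_i'$ has the same ends as the tight cut $X_i$, the triple intersection has capacity zero. It is finite and contains $u$, whereas the component of $u$ is infinite. This is a contradiction, so no three points of $I(u)$ span a tripod.

The group $K_u$ is generated by loops in $\Delta$ that use each edge at most twice. In a placement of length at most $L$, these generators move the position of $u$ by at most $2L$. That position is then within distance $L$ of their axes. Choose two generators that do not commute. Their axes overlap in length at most $4L$, since otherwise their commutator would fix a point. Hence any two placements of length at most $L$ put $u$ within distance $6L$. This proves (c), and also (d) for these components.

In case (a), prove (d) by keeping $p_0(u)$. In case (b), use a tight placement sending $u$ to the projection of $p_0(u)$ to the axis. No vertex then moves by more than $3\ell(p_0)$. ∎

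If $z$ centralizes $K_u$, we may replace $p$ by $zp$ on the component of $u$ and extend equivariantly. This *shift* does not change the labelling.

**Lemma 5.2.** Fix a type of basis of length $n$, and a set $Q$ of one or two vertices of $\Delta$. Modulo gauge changes outside $Q$, tight placements give $O((n+1)^{|Q|})$ labellings. In rank one they give $O((n+1)^{|Q|-1})$.

*Proof.* These labellings are the shortest ones of the given type, so we may fix the basis. It suffices to count the positions of chosen lifts of $Q$ modulo shifts.

The first vertex of $Q$ in a component has $O(n+1)$ positions, by Lemma 5.1. In case (b) we use that $K_u$ contains a nontrivial element of translation length at most $2n$. In rank one there is only one position modulo shifts.

For a second vertex in the same component, choose a lift joined to the first by the lift of a simple path in $\Delta$. Its position is within distance $n$ of the first. By Lemma 5.1 it has $O(n+1)$ possible positions. ∎

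**Theorem 5.3.** A network of rank $r\ge2$ has $O_r((\mu(N)+1)^{2r-3})$ types of minimal bases.

*Proof.* Put $M=\mu(N)+1$, and induct on $r$. By Theorems 3.1(d) and 4.1, it suffices to count the types of minimal bases adapted to one lightest splitting $S$. Fix a tight placement in $S$.

For such a basis, Lemma 2.4 shows that each $B_v$ is minimal for $N_v$ and that $q$ extends to tight placements. It also gives $\mu(N_v)<M$.

Suppose that $G_v$ has rank $r_v$ and that $N_v$ has $a_v$ orbits of atoms. By induction and Lemma 5.2, the number of local labellings modulo gauge changes away from atoms is
$$O_r(M^{2r_v-3+a_v}).$$
This also holds for $r_v=1$, where there are at most two types and Lemma 5.2 saves one power.

Now apply Observation 2.5. For an HNN extension the exponent is $2(r-1)-3+2=2r-3$. For a free product it is $(2r_1-2)+(2r_2-2)=2r-4$. ∎

*Proof of Theorem A.* Apply Theorem 5.3 to the Example in §2. For the running time, each shortest cyclic word has $O_r(1)$ images under elementary automorphisms. On a random-access machine, each image can be computed, put in its least rotation and looked up in a trie in linear time. ∎

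## 6. Compressed minimization

From now on, $r$ and a bound $s$ on $|V\Delta|$ are fixed. A *compressed network* is given by $\Delta$, capacities in binary, and SLPs for the labels of a placement in the Cayley tree of a reference basis. Another basis is specified by SLPs expressing the reference basis in it. Free trees are represented by their quotient graphs, which have bounded size, with compressed edge paths.

The following operations on compressed words take polynomial time: lengths and letter counts, factors, equality, longest common prefixes, pattern matching, free and cyclic reduction, and conjugacy in free groups, including finding a conjugator. A program whose rules may also extract factors can be converted to an SLP in polynomial time. See [Sc, Lo].

Local networks are computable in polynomial time. Their edges are the subpaths between consecutive occurrences of splitting edges, together with initial and final subpaths. In a binary SLP, each rule creates at most one new pair of consecutive occurrences. Its multiplicity is found by counting uses of that rule.

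### Computing tight placements

Fix a free tree. A *landmark* for $u$ is the centre of an ideal tripod whose ends are the attracting fixed points of elements $g_1,g_2,g_3$, where each $g_iu$ is within $8s^2$ edges of $u$ in $N$. There are polynomially many landmarks. They are computable from common prefixes of sufficiently high compressed powers.

A *cluster* of a tight placement is a component of the subgraph formed by all vertices and the edges of length zero. It contains at most one vertex from each orbit. Its *gates* are the initial directions of the edges leaving it.

By tightness, no gate carries more than half the capacity leaving a cluster. So a cluster with an outgoing edge has at least two gates. If it has exactly two, it can be moved equivariantly one step through either gate, and the placement stays tight.

**Lemma 6.1.** If the cluster of $u$ has at least three gates, then $u$ is placed at a landmark. A tight placement can be computed in polynomial time.

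*Proof.* In each cluster of the component, select two gates and an edge through each, equivariantly. Leave the cluster of $u$ through any gate. On entering a cluster, leave through a selected gate different from the one used to enter. This traces a geodesic.

Among the first $2s+1$ selected departures, two differ by an element $g$. Repeating the path between them gives a ray to the attracting fixed point of $g$. Also, $gu$ is within $8s^2$ edges of $u$. Three gates therefore exhibit a landmark.

For the algorithm, treat each component of $\Delta$ separately. Among tight placements, maximize first the number of orbits of zero-length edges, and then the number of orbits of clusters with at least three gates.

Suppose that $K_u$ is nonabelian. If some cluster has exactly two gates, slide it without backtracking. The gates of other orbits of clusters do not change unless an edge reaches length zero. By maximality this never happens, and the moving cluster never gains a third gate. So it slides forever, contrary to Lemma 5.1(c). Thus all vertices are at landmarks.

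Suppose that $K_u$ is infinite cyclic. If there were two orbits of clusters, we could slide one along the axis until a further edge reached length zero. So the zero-length edges contain a spanning tree of this component of $\Delta$, and its position on the axis is arbitrary. If $K_u=1$, all edges have length zero.

In each case there are polynomially many candidates, and we choose the shortest. ∎

### A bound on the change of basis

**Lemma 6.2.** Suppose that $\ell(B_0)\le n$, where $n\ge3$. There is a lightest splitting with an adapted minimal basis whose blow-up receives an equivariant $\exp(O_r(\log^rn))$-Lipschitz map from $T_{B_0}$.

*Proof.* Rank one is immediate. For $r\geq2$, run the descent of Lemma 3.2, starting at a splitting dual to a letter of $B_0$. There are $O(\log n)$ steps, and all the adapted bases have length $O(n^2)$.

At each step, choose the new local trees by induction. The maps to them have Lipschitz constant at most $\rho=\exp(O_r(\log^{r-1}n))$. The old local placements push forward to placements of length $O(\rho n^2)$. By Lemma 5.1(d), we can tighten them while moving atoms by $O(\rho n^2)$. The further move in Case 2 obeys the same bound, since $A$ is connected and meets each orbit at most once.

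So consecutive blow-ups are related by $O(\rho n^2)$-Lipschitz maps. A final minimization at the vertices makes the basis minimal, by Theorem 3.1(b). Multiplying the Lipschitz constants proves the lemma. ∎

### The algorithm

**Theorem 6.3.** Given a compressed network, a lightest splitting and an adapted minimal basis can be computed in polynomial time.

*Proof.* We induct on $r$, for all $s$ at once. Rank one is immediate.

One step of the descent takes time polynomial in the size of the current data. We compute a tight placement and the local networks, and apply the induction hypothesis to them. For Case 2, we enumerate up to translation the connected sets meeting each vertex orbit at most once. The remaining difficulty is to keep the data small over many steps.

*An auxiliary complex.* Start with the reference rose, with vertex $o$, and join $o$ to each vertex of $\Delta$ by a trivially labelled edge. Call this graph the *frame*. For each binary rule of the input SLPs, add a loop at $o$ and a triangle expressing the rule. Then add each edge of $\Delta$, together with a square identifying it with its label, divided into two triangles. The resulting complex $K$ collapses to the frame, so $\pi_1K=F$.

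Let $N_j$ be the 1-skeleton of the universal cover $\widetilde K$, with these capacities:

- $R$ on frame edges;
- $2^j$ times the given capacity on edges of $\Delta$;
- $1$ on all other edges.

Choose $R$ to be one more than the initial weighted length of the non-frame edges of $N_0$. Every essential cut contains a frame edge in its coboundary. So a splitting dual to a reference letter has weight less than $2m(N_0)$. Also $d_j\le d_{j+1}<2d_j$ on essential cuts. Hence a lightest splitting for $N_j$ has weight less than $2m(N_{j+1})$ in $N_{j+1}$.

Apply Lemmas 6.2 and 5.1(d) to $N$. They give an optimal splitting and basis, and a tight placement in the blow-up, for which the auxiliary edges have total weighted length less than $2^J$. Here $J$ is bounded by a fixed polynomial in the input size. By integrality, lightest splittings and minimal bases for $N_J$ are also lightest and minimal for $N$.

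Run the descent successively for $N_0,\dots,N_J$, starting each phase at the splitting found in the previous one. At the start of each phase and after each step, minimize the local bases and tighten the placement in the blow-up. Each resulting state $(B,S)$ satisfies, in $N_j$,
$$\omega(S)<2m(N_j),\qquad\ell(B)=\mu(S).\tag{5}$$

There are polynomially many steps. A phase $j\geq1$ starts with $\mu(S)\le2\mu(N_{j-1})$, and a step increases $\mu(S)$ by at most $2\omega(S)$. So all lengths are bounded by a number $L$ with polynomially many bits.

We store a state as the reduced paths $f(e)$ assigned to the edges of $K$ in the quotient $\Gamma$ of the blow-up. These paths include the images of the reference basis. It remains to recompress them to a size polynomial in $|K|$ and $\log L$.

*Every half-tree is connected in $N_j$.* In a connected network, an essential cut has finitely many components. Each is a cut of positive capacity, and their capacities add.

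For a half-tree of $S$, tightness excludes finite components, and (5) excludes two infinite components. Now consider a half-tree $Z$ of $T_{B_v}$. By (5) and Lemma 2.4, $B_v$ is minimal for the connected network $N_v$ and its placement is tight. If $Z$ were disconnected in $N_v$, then $\chi_{\partial Z}\in V_{d(Z)-1}(N_v)$, contrary to Theorem 3.1(c). Since the atoms are connected, $Z$ is connected in $N_j$.

*All occurrences of an edge are matched.* Each triangle of $\widetilde K$ maps to a tripod. Its legs match subpaths of the three sides in pairs. We claim that all occurrences of a given unoriented edge of $\Gamma$ in the paths $f(e)$ are connected by these matchings.

The occurrences correspond to the edges of $\delta Z$ for one half-tree $Z$. Each triangle has zero or two sides in $\delta Z$. A class of matched occurrences is therefore a mod 2 cocycle. Since $\widetilde K$ is simply connected, this class equals $\delta U$ for some vertex set $U$. As $Z$ and $Z^c$ are connected, $U$ is one of them. This proves the claim.

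*Recompression.* Mark the ends of the paths $f(e)$, the points mapping to tripod centres, and the ends of one occurrence of each edge of $\Gamma$. Mark the inverse paths correspondingly. There are $O_r(|K|)$ marks.

Every factor of these paths has an occurrence touching a mark. To see this, follow a chain of matchings from its first letter to the marked occurrence of that edge. Until the factor touches a mark, it lies inside a leg and is carried along whole, possibly inverted.

For a mark $z$ and $0\le i\le\lceil\log_2L\rceil$, let $W_{z,i}$ be the factor extending up to $2^i$ letters on each side of $z$. For $i\geq1$, it is a product of at most four factors of length at most $2^{i-1}$. Each of these occurs in some $W_{z',i-1}$, and compressed pattern matching finds such an occurrence.

This gives a program with factor extraction that has $O_r(|K|\log L)$ rules and produces all the $f(e)$. Convert it to an SLP. Its size is bounded independently of the number of steps already performed. Recompressing every state therefore gives polynomial total running time. ∎

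Apply Theorem 6.3 to the network of a word $u$. The element $u$ is primitive exactly when $\mu=1$. This proves **Theorem B(1)**.

**Corollary 6.4.** In polynomial time one can decide whether compressed words $g_1,\dots,g_r$ form a basis, and if so express the reference basis in them.

*Proof.* Minimize the network whose quotient has one vertex and loops $g_i$ of capacity 1, and compute a tight placement. The $g_i$ form a basis exactly when the resulting labels are a signed permutation of the letters. In that case, correct the computed change of basis by this permutation and by the conjugation given by the placement. ∎

## 7. Compressed equivalence

A compressed word can have exponentially many shortest images. We single out a canonical subfamily of bases whose types can be listed.

Fix an order on the letters $x_i^{\pm1}$. Define the *distinguished points* of certain vertex sets in a labelled Cayley tree as follows.

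- In the whole tree, every vertex is distinguished.
- In a finite subset of a line, the extreme points are distinguished.
- On an axis, a vertex is distinguished if it starts a ray reading the lexicographically least infinite word that can be read along the axis in either direction.

Distinguished points on an axis differ by elements of its stabilizer, so they are equivalent under shifts.

One such point is computable in polynomial time. By [I+], the Lyndon factorization of a compressed word, with equal factors grouped into powers, is computable in polynomial time. The least rotation of a word $z$ starts at one of these groups in $z^2$. Indeed, $z^2=a\lambda^eb$, where $\lambda$ is the Lyndon conjugate of the root of $z$, and $a$ and $b$ are a proper suffix and a proper prefix of $\lambda$. The Lyndon factors of $a$ exceed $\lambda$, and those of $b$ are smaller.

Define *special bases* recursively. In rank one, both bases are special. In higher rank, make the following choices.

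1. Choose a lightest splitting $S$ with a tight placement.
2. Choose special bases $B_v$ of the local networks.
3. Let $\alpha_1,\alpha_2$ represent the two orbits of atoms. Attach $\alpha_1$ at a distinguished point of $I(\alpha_1)$.
4. Attach $\alpha_2$ at a distinguished point of its set of positions in tight local placements that put $\alpha_1$ at the chosen point.

Every basis read from the resulting blow-up is special. Special bases exist by Lemma 5.1. They are minimal by Lemma 2.4 and Theorem 3.1(b).

The definition depends only on the function $\omega$, and not on the placement in $S$. This follows by induction. Lemma 2.3(b) determines the local weight functions from $\omega$. By Lemma 2.4, an attaching map extends to tight local placements exactly when the resulting basis is minimal. In particular, $\mathcal G(N)$ preserves the set of special bases.

**Proposition 7.1.** Given a compressed network, one can compute in polynomial time a list of bases containing every type of special basis.

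*Proof.* We induct on $r$. Rank one is immediate.

First we list splittings, with adapted bases, that represent all $\mathcal G(N)$-orbits of lightest splittings. If $m=0$, §4 shows that the splittings to which one minimal basis is adapted suffice.

If $m>0$, carry out Step 1 of §4, which takes boundedly many moves. Move (R1) uses Theorem 6.3. Move (R2) uses enumeration of connected sets meeting each orbit at most once. Then enumerate the polynomially many tuples of the form described in Addendum 4.2, and test them by Corollary 6.4. For each basis found, list all splittings to which it is adapted.

For each listed splitting, compute a tight placement and apply the induction hypothesis to its local networks. For each choice of listed local bases and each ordering of the atom orbits, try the following attaching points.

- For $\alpha_1$, try any one vertex if $K_{\alpha_1}=1$, one distinguished point of the axis if $K_{\alpha_1}$ is infinite cyclic, and all landmarks otherwise.
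- For $\alpha_2$, do the same if the two atoms lie in different components of the local quotients.
- If they lie in the same component, try all landmarks for $\alpha_2$, and all points $g\,q(\alpha_1)$ such that $g\alpha_1$ is within $s+2$ edges of $\alpha_2$.

Up to shifts, these candidates include all distinguished choices. To see this, consider a tight placement with an atom at an extreme point of its finite set of allowed positions. Its cluster cannot be free to move in two opposite directions. So either the cluster has at least three gates and Lemma 6.1 applies, or the atom is $\alpha_2$ and its cluster contains a translate of $\alpha_1$.

Output the resulting bases with all their signed permutations. The recursion has depth at most $r$, so the running time is polynomial.

Now let $B$ be special. After applying an element of $\mathcal G(N)$, we may assume that its splitting is listed, and we may use the computed placement. Each $B_v$ has the same type as some listed $B_v'$. The element of $\mathcal G(N_v)$ taking $B_v$ to $B_v'$ transports tight placements and distinguished points, and preserves labellings. Shifts also preserve labellings. By Observation 2.5, some output basis has the same type as $B$. ∎

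*Proof of Theorem B(2).* Compute the lists for the networks of $u$ and $v$, and rewrite each word in every basis of its list. Accept if some rewritten $u$ is conjugate to some rewritten $v$.

If an automorphism takes $u$ to $v$, it takes special bases for $u$ to special bases for $v$ with the same labellings. So the algorithm accepts. Conversely, if it accepts, the two changes of basis and the conjugator give an automorphism taking $u$ to $v$. This automorphism is computable in polynomial time by Corollary 6.4. ∎
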